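\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\nn}{\mathbf n}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Periods in intervals close to the mean spacing]{Periods of closed trajectories in intervals close to the mean spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petkov and Stoyanov found the asymptotic number of periodic points of order $n$ whose periods lie in an interval of length $e^{-\delta n}$, for small $\delta$ and under spectral estimates for Ruelle operators. We prove that for almost every H\"older roof function the asymptotic holds in the whole range $\delta<h(m_0)$, with no spectral hypothesis. It even holds for intervals that exceed the mean spacing only by a power of $n$. The spectral estimates alone imply no fixed fraction of this range. We obtain the corresponding results for almost every time change of a hyperbolic flow, almost every negatively curved metric and almost every open billiard, in all dimensions and without pinching conditions.
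\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the closed trajectories of a hyperbolic flow whose periods lie in a very short interval. Let $h>0$ be the topological entropy and let $\pi(T)$ be the number of primitive closed trajectories of period at most $T$. For a weak-mixing flow on a basic set one has $\pi(T)\sim e^{hT}/(hT)$ \cite{PP}. The mean spacing of the periods near $T$ is therefore $Te^{-hT}$, and an asymptotic formula in $[T,T+e^{-\delta T}]$ is conceivable only for $\delta<h$.

The known results cover part of this range. Using the estimates of Dolgopyat \cite{D1}, Pollicott and Sharp \cite{PoS} proved for negatively curved surfaces that
\[
\pi(T)={\rm li}(e^{hT})+O(e^{(h-c)T}),\qquad c>0, \tag{1.1}
\]
which settles small $\delta$. For compact hyperbolic surfaces the trace formula gives $\delta<h/4$. For the modular surface Bykovskii \cite{By} reached $\delta<h/2$, which is optimal there; see \cite{Ru} for a recent account. For generic smooth suspensions of angle-multiplying maps, the error term of Tsujii \cite{T} gives a range contained in $\delta<h/4$. We know of no earlier result that passes $h/2$. We shall reach the whole range $\delta<h$ for almost every flow in several classes.

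We begin with the symbolic setting of Petkov and Stoyanov \cite{PS}. Let $A$ be an aperiodic $\kappa_0\times\kappa_0$ matrix of zeros and ones, $\kappa_0\ge2$, and let $\sigma$ be the shift on the one-sided space $\Sigma_A^+$. For $0<\theta<1$ let $\FF_\theta$ be the space of functions that are Lipschitz for the usual metric $d_\theta$, with Lipschitz constant $|\cdot|_\theta$. Given a positive $f\in\FF_\theta$, write $f^n=f+\dots+f\circ\sigma^{n-1}$ and define $P>0$ by $\Pr(-Pf)=0$, where $\Pr$ is the pressure. Let $m_0$ be the equilibrium state of $-Pf$, and put
\[
\alpha=\int f\,dm_0,\qquad \sigma_0^2=\frac{d^2}{ds^2}\Pr(-sf)\Big|_{s=P}.
\]
The entropy of $m_0$ is $h(m_0)=P\alpha$. For real $u$ set
\[
\LL_uF(x)=\sum_{\sigma y=x}e^{(-P+iu)f(y)}F(y),\qquad
\|F\|_{\theta,u}=\|F\|_\infty+\frac{|F|_\theta}{\max(1,|u|)}.
\]

\begin{defn}[\cite{PS}]
We call $f$ \emph{weakly contracting} if for every $\beta>0$ there are $\rho\in(0,1)$, $a_0\ge1$ and $C$ such that
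\[
\|\LL_u^n\|_{\theta,u}\le C\rho^n|u|^\beta,\qquad n\ge0,\quad |u|\ge a_0. \tag{1.2}
\]
\end{defn}

For an interval $I$ let $N_n(I)=\#\{\xi:\sigma^n\xi=\xi,\ f^n(\xi)\in I\}$. The main theorem of \cite{PS} states that if $f$ is non-lattice and weakly contracting, $p<q$, and $\ep_n=e^{-\delta n}$ with $0<\delta<|\log\rho|/3$, then
\[
N_n\big([z+n\alpha+p\ep_n,\,z+n\alpha+q\ep_n]\big)\sim e^{P(z+n\alpha)}\frac{(q-p)\ep_n}{\sqrt{2\pi n}\,\sigma_0} \tag{1.3}
\]
uniformly in $0\le z\le\alpha$. For $\delta\ge h(m_0)$ the right side tends to zero, so (1.3) is false.

We use prevalence in the sense of Hunt, Sauer and Yorke \cite{HSY}.

\begin{defn}
Let $\mathcal U$ be an open subset of a real Fr\'echet space $\mathcal X$. A property holds for \emph{almost every} element of $\mathcal U$ if there is a compactly supported Borel probability measure $\mu$ on $\mathcal X$ such that, for every $x\in\mathcal X$ and $\mu$-almost every $V$, either $x+V\notin\mathcal U$ or $x+V$ has the property.
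\end{defn}

Such a property holds on a dense subset of $\mathcal U$. Put
\[
G_n(t)=\frac{1}{\sqrt{2\pi n}\,\sigma_0}\exp\Big(-\frac{(t-n\alpha)^2}{2n\sigma_0^2}\Big),\qquad
\lambda_n(I)=\int_Ie^{Pt}G_n(t)\,dt.
\]
Our main result is the following.

\begin{thm}
Almost every positive $f\in\FF_\theta$ is non-lattice and weakly contracting, and satisfies, for some $C=C(f)$,
\[
N_n(I)=\big(1+O(n^{-1/2})\big)\lambda_n(I)+O(n^C) \tag{1.4}
\]
uniformly over all intervals $I\subset[n\alpha-\sqrt n,n\alpha+\sqrt n]$. The same formula holds for the points of least period $n$. In particular, $(1.3)$ holds for every $0<\delta<h(m_0)$, and more generally whenever $\ep_n\to0$ and $\ep_n\ge n^{C+1}e^{-nh(m_0)}$.
\end{thm}

The next theorem describes what the hypothesis of \cite{PS} gives by itself. Part (a) enlarges the range of \cite{PS} for every $\beta<1$. Part (b) shows that ``almost every'' in Theorem 1 cannot be replaced by ``every weakly contracting''.

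\begin{thm}
{\rm(a)} Suppose that $(1.2)$ holds for some $\beta\in(0,1]$ and $\rho\in(0,1)$, and let $0<\delta<|\log\rho|/(1+2\beta)$. Then
\[
N_n(I)=\big(1+O(n^{-1/2})\big)\lambda_n(I) \tag{1.5}
\]
uniformly over the intervals $I\subset[n\alpha-2\sqrt n,n\alpha+2\sqrt n]$ with $|I|\ge e^{-\delta n}$.

{\rm(b)} For every $c>0$ there are a full shift and a non-lattice weakly contracting $f$ for which $(1.3)$ fails with $\delta=c\,h(m_0)$.
\end{thm}

For flows we prove that, with some $C,c>0$ and uniformly in $0<\Delta\le1$,
\[
\pi(T+\Delta)-\pi(T)=\big(1+O(e^{-cT})\big)\lambda+O\big(T^C(1+\sqrt\lambda)\big),\quad
\lambda=\int_T^{T+\Delta}\frac{e^{ht}}{t}\,dt, \tag{1.6}
\]
as $T\to\infty$. Below $r$ is an integer or $\infty$. \emph{When $r=\infty$, the factors $T^C$ and $n^C$ are to be replaced by $T^{C\log T}$ and $n^{C\log n}$.}

\begin{thm}
The asymptotic $(1.6)$ holds in the following cases.

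{\rm(a)} For the suspension flow under almost every positive $f\in\FF_\theta$. Here the number $\sum_mN_m((T,T+\Delta])$ also satisfies $(1.6)$, with $\lambda=\alpha^{-1}\int_T^{T+\Delta}e^{Pt}dt$.

{\rm(b)} For the time change by almost every positive $\tau\in C^r(M)$, $r\ge1$, of a given $C^2$ flow on a closed manifold $M$, restricted to a hyperbolic basic set that is not a single orbit.

{\rm(c)} For the geodesic flow of almost every $C^r$ metric of negative sectional curvature, $r\ge3$, on a closed connected manifold of any dimension.

In {\rm(b)} and {\rm(c)} the roof function of the symbolic model is weakly contracting.
\end{thm}

For the sum in (a), Theorem 2 of \cite{PS} gives upper and lower bounds that differ by a factor of order $T$, and only for small $\delta$.

Finally, let $K=K_1\cup\dots\cup K_{\kappa_0}\subset\R^d$, $d\ge2$, $\kappa_0\ge3$, where the $K_i$ are convex bodies with $C^r$ boundaries of positive curvature, $r\ge3$. Assume the no-eclipse condition: no $K_l$ meets the convex hull of two of the other bodies. Described by their support functions, these obstacles form an open subset of $C^r(S^{d-1})^{\kappa_0}$.

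\begin{thm}
For almost every such obstacle, the roof function of the billiard flow in the exterior of $K$ is weakly contracting and $(1.6)$ holds. The number of primitive closed trajectories with exactly $n$ reflections and length in $I$ is
\[
\big(1+O(n^{-1/2})\big)\frac{\lambda_n(I)}{n}+O(n^C),
\]
uniformly over the intervals $I\subset[n\alpha-\sqrt n,n\alpha+\sqrt n]$.
\end{thm}

Theorem 4 of \cite{PS} treats small $\delta$ and assumes pinching, or related regularity and non-integrability conditions. From (1.6) we get at once the following.

\begin{cor}
For the flows in Theorems $3$ and $4$ and every $0<\delta<h$,
\[
\pi(T+e^{-\delta T})-\pi(T)\sim e^{(h-\delta)T}/T.
\]
Moreover, consecutive periods near $T$ differ by $O(T^Ce^{-hT})$ for some $C$.
\end{cor}

\begin{rem}
The power of $T$ in (1.6) cannot be removed, and its exponent cannot be chosen independently of $\theta$; see Sect.~5.4. We do not determine the best exponent, nor the best $c$. Our method needs infinitely many parameters, so it says nothing about generic metrics of constant curvature.
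\end{rem}

The proofs rest on a counting observation. Perturb the system at random on cells of size $e^{-L}$. A closed trajectory of length $n$ is determined by $O(1+n/L)$ of the cells it visits. If $L$ is comparable to $n$, only polynomially many trajectories can therefore stay within the cells visited by $n^2$ given ones. Every other trajectory depends on random variables that those $n^2$ do not see. This lets us estimate moments of order $n^2$, and so treat all intervals at once.

Random perturbations and the Borel--Cantelli lemma were used for periodic orbits by Kaloshin and Hunt \cite{KH} and by Tsujii \cite{T}. Gossart \cite{G} found the limit law of oscillatory sums over periodic points for random roof functions, for times up to a constant multiple of the logarithm of the frequency. Dolgopyat \cite{D2} proved exponential mixing for topologically generic H\"older suspensions. Local perturbations of the metric give \emph{lower} bounds for gaps in the length spectrum, on a dense set of metrics (Schenck \cite{S}) and on a prevalent set (Drach and Kaloshin \cite{DK}).

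Sect.~2 fixes notation. Sect.~3 contains the deterministic estimates and the proof of Theorem 2. The probabilistic argument occupies Sects.~4 and 5, where we prove Theorems 1 and 3(a). It is applied to time changes in Sect.~6, to geodesic flows in Sect.~7 and to billiards in Sect.~8.

\section{Preliminaries}

The letters $C,c$ denote positive constants that may change from line to line. A \emph{dyadic} number is one of the form $2^{-j}$. We write $\hat F(u)=\int F(t)e^{-iut}dt$.

\subsection{Transfer operators}
Words are always admissible. For a word $w$ let $[w]$ be its cylinder and $\chi_w$ the indicator of $[w]$. Choose $x_w\in[w]$, taking $x_w=www\ldots$ whenever this sequence is admissible. Put
\[
d_0=\min f,\qquad Z_n(s)=\sum_{\sigma^n\xi=\xi}e^{-sf^n(\xi)}.
\]
We recall some facts from \cite[Chs.~2--5]{PP}. If $x$ and $y$ share their first $m+k$ symbols, then
\[
|f^m(x)-f^m(y)|\le C\theta^k. \tag{2.1}
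\]
By the Ruelle--Perron--Frobenius theorem,
\[
\LL_0^m1\le C,\qquad \sum_{|w|=m}e^{-Pf^m(x_w)}\le C,\qquad \LL_0^m\chi_i\ge c, \tag{2.2}
\]
the last for every symbol $i$ and large $m$. The Lasota--Yorke inequality reads
\[
\|\LL_u^mF\|_{\theta,u}\le C\big(\|F\|_\infty+\theta^m\|F\|_{\theta,u}\big). \tag{2.3}
\]

The spectral radius of $\LL_u$ is less than $1$ unless $uf$ is cohomologous to a function with values in a coset of $2\pi\mathbb Z$. In that case $\LL_{ku}$ has spectral radius $1$ for all integers $k$. Hence (1.2) implies that $f$ is non-lattice, that $\sigma_0>0$, and that the spectral radius is less than $1$ for all $u\ne0$.

The function $\Pr(-sf)$ extends analytically to a disc $|s-P|\le a$. For small $a$, some $\rho_1<1$ and $|u|\le a$,
\[
\begin{gathered}
Z_n(P-iu)=e^{n\Pr((-P+iu)f)}+O(\rho_1^n),\\
\Pr((-P+iu)f)=i\alpha u-\tfrac12\sigma_0^2u^2+O(|u|^3)
\end{gathered}\tag{2.4}
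\]
(see also \cite[Lemma 1]{PS}).

\subsection{Random perturbations}
Our random variables $\omega_j$ are independent, with density $\varrho(t)=c\exp(-1/(1-t^2))$ on $(-1,1)$. It is classical that $|\hat\varrho(b)|\le Ce^{-c\sqrt{|b|}}$. Since $\varrho$ is a probability density of positive variance, it follows that $|\hat\varrho(b)|\le\exp(-c\min(b^2,|b|^{1/2}))$ for all real $b$. The function $\min(s,s^{1/4})$ is concave, hence subadditive. So for a finite real vector $b$ with Euclidean norm $\|b\|$,
\[
\Big|\mathbb E\exp\Big(i\sum b_j\omega_j\Big)\Big|\le\exp\big(-c\min(\|b\|^2,\|b\|^{1/2})\big). \tag{2.5}
\]
By Fourier inversion, $\sum b_j\omega_j$ has density at most $C/\|b\|$.

The indices $j$ are divided into disjoint finite sets $J_L$, $L\ge1$, called \emph{levels}. The measure $\mu$ of Definition 2 will be the law of a series $V_\omega=\sum_LV_L$, where $V_L$ is linear in $(\omega_j)_{j\in J_L}$ and the series converges in $\mathcal X$ uniformly in $\omega$. Thus $\mu$ has compact support.

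Fix $x\in\mathcal X$. By a \emph{box} we mean a set of $\omega$ obtained by restricting finitely many coordinates to closed intervals with rational ends. Each $\omega$ with $x+V_\omega\in\mathcal U$ lies in a box on which $x+V_\omega$ ranges over an arbitrarily small compact convex subset of $\mathcal U$. There are countably many boxes, so it suffices to prove our statements almost surely on one such box. We always make this reduction. It does not affect the high levels, and it makes all geometric constants uniform in $\omega$.

\section{The case of a Markov shift}

\subsection{Sums over periodic points}
The following lemma uses Ruelle's telescoping argument \cite{R}, as does \cite[Lemma 2]{PS}. The gain comes from using the supremum norm for short words.

\begin{lem}
Assume $(1.2)$ with $\beta\le1$. Then
\[
|Z_n(P-iu)|\le Cn\rho^n|u|^{2\beta}\qquad\text{for }|u|\ge a_0,
\]
and $|Z_n(P-iu)|\le C\rho_1^n$ for $a\le|u|\le a_0$, with some $\rho_1<1$.
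\end{lem}

\begin{proof}
For $1\le m\le n$ put $Y_m=\sum_{|w|=m}\LL_u^n\chi_w(x_w)$. Our choice of the points $x_w$ gives $Y_n=Z_n(P-iu)$. If $w'$ denotes $w$ without its last symbol, then
\[
Y_m-Y_{m-1}=\sum_{|w|=m}\big(\LL_u^n\chi_w(x_w)-\LL_u^n\chi_w(x_{w'})\big),\qquad d_\theta(x_w,x_{w'})\le\theta^{m-1}.
\]
For $|w|=m$ the value $\LL_u^m\chi_w(x)$ is $e^{(-P+iu)f^m(wx)}$ or $0$, so $\|\LL_u^m\chi_w\|_{\theta,u}\le Ce^{-Pf^m(x_w)}$. Estimate each difference either by the supremum norm or by the Lipschitz constant, and $Y_1$ by the supremum norm. By (2.2),
\[
|Z_n(P-iu)|\le C\sum_{m=1}^n\min\big(1,(1+|u|)\theta^m\big)\,\|\LL_u^{n-m}\|_{\theta,u}. \tag{3.1}
\]
The second claim follows, since on $a\le|u|\le a_0$ the powers of $\LL_u$ decay exponentially, uniformly by compactness.

Next we show that $\rho\ge\theta^\beta$. Take $m$ large, $u=\theta^{-m}$ and $x\in\Sigma_A^+$. Let $F$ be a function of the first $m$ symbols with $|F|\le1$ and $F(wx)=e^{-iuf^m(wx)}$ for $|w|=m$. Then $\|F\|_{\theta,u}\le3$, and
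\[
c\le\LL_0^m1(x)=\LL_u^mF(x)\le C\rho^m\theta^{-m\beta}.
\]
Letting $m\to\infty$ proves the inequality. Therefore $\min(1,|u|\theta^m)\le(|u|\theta^m)^\beta\le|u|^\beta\rho^m$, and (3.1) gives the first claim.
\end{proof}

\subsection{Proof of Theorem 2}
(a) Choose $\delta<\delta'<|\log\rho|/(1+2\beta)$ and put $u_n=e^{\delta'n}$. Selberg's construction \cite{V} gives continuous integrable functions $F^-\le\mathbf 1_I\le F^+$ with Fourier transforms supported in $[-u_n,u_n]$ and $\int|F^\pm-\mathbf 1_I|=2\pi/u_n$. In particular $|\hat F^\pm|\le2|I|$ for large $n$. Let $\mu_n$ be the measure that places the mass $e^{-Pf^n(\xi)}$ at $f^n(\xi)$ for each $\xi$ with $\sigma^n\xi=\xi$. Then
\[
\int F^\pm d\mu_n=\frac1{2\pi}\int\hat F^\pm(u)Z_n(P-iu)\,du.
\]
By Lemma 1, the region $|u|\ge a$ contributes $O(|I|(\rho_1^n+n\rho^nu_n^{1+2\beta}))=O(|I|e^{-cn})$. By (2.4), the region $|u|\le a$ contributes $\int F^\pm p_n\,dt+O(|I|e^{-cn})$, where
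\[
p_n(t)=\frac1{2\pi}\int_{-a}^ae^{n\Pr((-P+iu)f)-iut}du=G_n(t)+O(1/n)
\]
uniformly in $t$. The last estimate holds because the integrand differs from the Gaussian one by $O(n|u|^3e^{-cnu^2})$.

Thus $\mu_n(I)=\int_IG_n\,dt+O(|I|/n)$. In our range $G_n\ge cn^{-1/2}$. Divide $I$ into intervals of lengths between $e^{-\delta n}$ and $1/n$. On each of them $e^{Pt}$ is constant up to a factor $1+O(1/n)$, and (1.5) follows.

We note for later use that (1.5) also holds for the points of least period $n$ if, in addition, $\delta<h(m_0)/2$. Indeed, a point with a smaller least period $m$ and $f^n(\xi)\le t$ has $f^m(\xi)\le t/2$. There are at most $e^{Pt/2}\sum_{m\le n}Z_m(P)\le Cne^{Pt/2}$ such points.

(b) Let $f_1$ be weakly contracting on the full shift on two symbols, with associated number $P_1$ and operators $\LL_{1,u}$. Such a function exists by Theorem 1, whose proof does not use (b). On the product with the full shift on $k$ symbols define $f(x,y)=f_1(x)+P_1^{-1}\log k$. Then $P=P_1$ and $h(m_0)\ge\log k$. Up to a constant factor of modulus one,
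\[
\LL_u^nF(x,y)=k^{-n}\sum_{|w|=n}\LL_{1,u}^n[F(\cdot,wy)](x).
\]
Hence $\|\LL_u^n\|_{\theta,u}\le\|\LL_{1,u}^n\|_{\theta,u}+C\theta^n$, and $f$ is weakly contracting. On the other hand, $f^n$ takes at most $2^n$ values on the fixed points of $\sigma^n$. If $c\log k>\log2$, then $\ep_n=o(2^{-n})$. So for every large $n$ the left side of (1.3) vanishes for some $z\in[0,\alpha]$. \qed

\subsection{Long intervals for the suspension}
The next lemma is essentially due to Pollicott and Sharp \cite{PoS}. We include a proof because (1.2) concerns only the line $\operatorname{Re}s=P$.

\begin{lem}
If $f$ is weakly contracting, the suspension flow under $f$ satisfies $(1.1)$ with $h=P$, and $\sum_mN_m([0,T])=e^{PT}/(P\alpha)+O(e^{(P-c)T})$.
\end{lem}

\begin{proof}
We have $|Z_n(s)|\le Ce^{Cn}$ for $|\operatorname{Re}s-P|\le1$. Apply the two-constants theorem in half-discs of radius $a/4$ with diameters on $\operatorname{Re}s=P$. Apply it to $Z_n(s)$ when the centre is at distance at least $a/2$ from $P$, and to $Z_n(s)-e^{n\Pr(-sf)}$ otherwise. By Lemma 1 (with $a/4$ in place of $a$) and (2.4), these functions are $O(e^{-cn}(1+|s|)^2)$ in a strip around the line.

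Consequently $\sum_nZ_n(s)$ and $-\sum_nZ_n'(s)/n$ extend to a half-plane $\operatorname{Re}s>P-c$ with polynomial growth. Their only pole there is at $P$; it is simple, with residues $1/\alpha$ and $1$ respectively. Both series are Laplace transforms of positive measures. By the classical Tauberian theorem for such transforms (see \cite{PoS}), the mass of $[0,T]$ is the residue times $e^{PT}/P$, up to $O(e^{(P-c)T})$.

The first series gives the second claim. The measure of the second series places the mass $T_\gamma$ at every positive multiple of each primitive period $T_\gamma$. Discarding the proper multiples and summing by parts gives (1.1).
\end{proof}

\section{Random periods}

In this section $\psi$ is a function with $\hat\psi\in C_0^\infty(\{|u|>1/2\})$, and $\Theta(y)=(1+|y|)^{-N_0}$ with $N_0\ge2$.

\subsection{Moments of linear forms}
Consider finitely many random variables
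\[
Y_\gamma=b_\gamma+\sum_ja_{\gamma j}\omega_j,\qquad a_{\gamma j}\ge0,\quad\gamma\in W.
\]
For $\Gamma\subset W$ let $J(\Gamma)$ be the set of $j$ with $a_{\gamma j}\ne0$ for some $\gamma\in\Gamma$. We say that $\gamma$ is \emph{$\eta$-free of $\Gamma$} if
\[
\sum_{j\notin J(\Gamma)}a_{\gamma j}^2\ge\eta^2.
\]

\begin{lem}
Let $k,D\ge1$ and $0<\ep\le\eta$. Suppose that for every $\Gamma\subset W$ with $\#\Gamma\le k$, all but at most $D$ elements of $W$ are $\eta$-free of $\Gamma$. Put $Q'=\ep\,\#W/\eta$. Then for every real $t$,
\[
\Big\|\sum_{\gamma\in W}\Theta\Big(\frac{Y_\gamma-t}{\ep}\Big)\Big\|_{L^k}\le C(Q'+D), \tag{4.1}
\]
\[
\Big\|\sum_{\gamma\in W}\psi\Big(\frac{Y_\gamma-t}{\ep}\Big)\Big\|_{L^{2k}}\le C\sqrt{D(Q'+D)}+C\,\#W\exp\Big(-\frac ck\sqrt{\frac\eta\ep}\Big), \tag{4.2}
\]
where $C$ and $c$ depend only on $\Theta$ and $\psi$.
\end{lem}

\begin{proof}
Write $\Theta_\gamma$ and $\psi_\gamma$ for the summands. Fix $\Gamma=\{\gamma_1,\dots,\gamma_i\}$ with $i<k$, and condition on the variables in $J(\Gamma)$. This determines $\Theta_{\gamma_1}\cdots\Theta_{\gamma_i}$. If $\gamma$ is $\eta$-free of $\Gamma$, then $Y_\gamma$ has conditional density at most $C/\eta$, so the conditional mean of $\Theta_\gamma$ is at most $C\ep/\eta$. For the other $\gamma$ we use $\Theta_\gamma\le1$. Thus the conditional mean of $\sum_\gamma\Theta_\gamma$ is at most $CQ'+D$. Induction on $i$ gives (4.1).

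For (4.2), split $\hat\psi$ into two parts and conjugate one of the resulting sums. We may thus assume that $\hat\psi$ is supported in $(1/2,\infty)$. The $2k$-th moment is the sum of the terms
\[
\mathbb E\big(\psi_{\gamma_1}\cdots\psi_{\gamma_k}\overline{\psi_{\gamma_1'}}\cdots\overline{\psi_{\gamma_k'}}\big).
\]
Put $\Gamma=\{\gamma_1,\dots,\gamma_k\}$, and suppose that some $\gamma_i'$ is $\eta$-free of $\Gamma$. Write each factor as a Fourier integral, with frequencies $u_l,u_l'>1/2$. For $j\notin J(\Gamma)$ the coefficient of $\omega_j$ in the resulting phase is $-\ep^{-1}\sum_lu_l'a_{\gamma_l'j}$. Its modulus is at least $a_{\gamma_i'j}/(2\ep)$, because all $a_{\gamma j}$ are non-negative. The vector of coefficients therefore has norm at least $\eta/(2\ep)$. By (2.5) the term is at most $C^k\exp(-c\sqrt{\eta/\ep})$ in modulus. There are at most $(\#W)^{2k}$ such terms.

In the remaining terms there are at most $D^k$ choices of $(\gamma_1',\dots,\gamma_k')$ for each $(\gamma_1,\dots,\gamma_k)$. Since $|\psi|\le C\Theta\le C$, they contribute at most $C^kD^k\,\mathbb E(\sum_\gamma\Theta_\gamma)^k$. Now (4.1) gives (4.2).
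\end{proof}

\subsection{Admissible families}
Let $\OO_1\subset\OO_2\subset\cdots$ be finite sets with $\#\OO_n\le e^{Cn}$. To each $\gamma\in\OO_n$ attach a random period $T_\gamma(\omega)\in[0,Cn]$. Let $\eta_L>0$ be a sequence of one of two types:
\begin{itemize}
\item $\log(1/\eta_L)\sim p_0L$ for a constant $p_0>0$, in which case we put $\ell_n=n$;
\item $\log(1/\eta_L)\sim L\log L$, in which case we put $\ell_n=n^{\log n}$.
\end{itemize}

\begin{defn}
The family $(T_\gamma)$ is \emph{admissible} if for all large $L$ and $2\le n\le L^2$ there are $b_\gamma\in\R$ and $a_{\gamma j}\ge0$ ($\gamma\in\OO_n$, $j\in J_L$), depending measurably on the variables outside $J_L$ only, such that for all $\omega$:

(A1) $|T_\gamma-Y_\gamma|\le Cn\eta_L^{4/3}$, where $Y_\gamma=b_\gamma+\sum_{j\in J_L}a_{\gamma j}\omega_j$;

(A2) $\sum_ja_{\gamma j}^2\le Cn^2\eta_L^2$;

(A3) if $\Gamma\subset\OO_n$ and $\#\Gamma\le n^2$, all but at most $n^{C(1+n/L)}$ elements of $\OO_n$ are $\eta_L$-free of $\Gamma$.
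\end{defn}

Fix an admissible family and, for each $n$, a non-random collection $\mathcal W_n$ of at most $e^{Cn}$ subsets of $\OO_n$. For $W\in\mathcal W_n$ let $\nu_W=\sum_{\gamma\in W}\delta_{T_\gamma}$ be the counting measure of the periods.

\begin{prop}
Let $B\ge1$ be an integer and let $N_0$ be large. There is a constant $C$, and for large $n$ and dyadic $\ep\in[e^{-Bn},e^{-n/B}]$ there is a dyadic $R=R(n,\ep)\in[\ep^{19/20},\ep^{1/2}]$, with the following property. Almost surely, for all large $n$, all such $\ep$, all $W\in\mathcal W_n$ and all $t\in\R$,
\[
\sum_{\gamma\in W}\Theta\Big(\frac{T_\gamma-t}\ep\Big)\le\ell_n^C(1+Q), \tag{4.3}
\]
\[
\Big|\sum_{\gamma\in W}\psi\Big(\frac{T_\gamma-t}\ep\Big)\Big|\le\ell_n^C\big(1+\sqrt Q+\ep^{1/10}Q\big), \tag{4.4}
\]
where $Q=Q(t)=(\ep/R)\,\nu_W([t-R,t+R])$.
\end{prop}

\begin{proof}
Choose $L$ so that $\eta=\eta_L$ lies in $[\ep^{19/20},\ep^{9/10}]$. Then $L\asymp n$ or $L\asymp n/\log n$, according to the type of $\eta_L$. Hence $n\le L^2$, and the number in (A3) is at most $D=\ell_n^C$. By (A1), $|T_\gamma-Y_\gamma|\le\ep^{11/10}$. Let $R$ be the dyadic number in $[4n^3\eta,8n^3\eta)$.

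Condition on the variables outside $J_L$. By (A2) and Hoeffding's inequality, outside an event of probability $e^{-n^2}$ we have
\[
|Y_\gamma-b_\gamma|\le n^3\eta\qquad\text{for all }\gamma\in\OO_n. \tag{4.5}
\]
Fix $W$ and a point $t'\in\ep^{11/10}\mathbb Z\cap[-2,Cn+2]$. Put
\[
W'=\{\gamma\in W:|b_\gamma-t'|\le2n^3\eta\},\qquad Q'=\ep\,\#W'/\eta.
\]
The set $W'$ does not depend on the variables of level $L$, so Lemma 3 applies to it with $k=n^2$. The last term of (4.2) is at most $1$, since $\eta/\ep\ge e^{n/(20B)}$. By Markov's inequality, outside an event of probability $2e^{-n^2}$,
\[
\sum_{W'}\Theta\Big(\frac{Y_\gamma-t'}\ep\Big)\le C(Q'+D),\qquad
\Big|\sum_{W'}\psi\Big(\frac{Y_\gamma-t'}\ep\Big)\Big|\le C\sqrt{D(Q'+D)}. \tag{4.6}
\]
There are at most $e^{Cn}$ triples $(\ep,W,t')$. By the Borel--Cantelli lemma, almost surely (4.5) and (4.6) hold for all of them when $n$ is large.

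Let $|t-t'|\le\ep^{11/10}$. By (4.5), every $\gamma\in W'$ has $|T_\gamma-t|\le R$, so $Q'\le8n^3Q$. Replacing $Y_\gamma-t'$ by $T_\gamma-t$ moves the arguments in (4.6) by at most $2\ep^{1/10}$. This changes the first sum by a bounded factor. Since $|\psi'|\le C\Theta$, it changes the second by at most $C\ep^{1/10}(Q'+D)$.

Every $\gamma\in W\setminus W'$ has $|T_\gamma-t|\ge\eta$. These elements contribute at most $Ce^{Cn}\ep^{N_0/20}\le1$ to either sum if $N_0$ is large. The same bound covers the whole sum when $t\notin[-1,Cn+1]$.
\end{proof}

From now on we discard a null set, so that Proposition 1 holds for all $B$ and for the three functions $\psi$ used below.

\section{Asymptotics in short intervals}

\subsection{Passing to shorter intervals}
We first show that equidistribution at one exponentially small scale implies equidistribution at all smaller scales, up to the error we have announced.

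\begin{prop}
Almost surely, for every $b>0$ there are $C,c>0$ such that the following holds for large $n$, with $\Delta_0=e^{-bn}$. Let $W\in\mathcal W_n$, $t_0\in\R$, $H>0$ and $0\le\kappa\le1/2$. Suppose that
\[
|\nu_W(I')-H\Delta_0|\le\kappa H\Delta_0 \tag{5.1}
\]
for all intervals $I'\subset[t_0-\Delta_0^{1/8},t_0+\Delta_0^{1/8}]$ of length $\Delta_0$. Then for every interval $I$ with $t_0\in\bar I$ and $|I|\le\Delta_0$,
\[
\big|\nu_W(I)-H|I|\big|\le C(\kappa+e^{-cn})H|I|+\ell_n^C\big(1+\sqrt{H|I|}\big).
\]
\end{prop}

\begin{proof}
Write $\nu=\nu_W$. By (5.1), $H\le2e^{Cn}/\Delta_0$. So we can fix $B$, independently of $H$, with $2He^{-Bn}\le1$ and $e^{-n/B}\ge\Delta_0^{1/2}$. Let $\ep_*$ be the least dyadic number not below $e^{-Bn}$, and $\ep_0$ the greatest one not above $\Delta_0^{1/2}$.

\emph{Step 1: upper bounds.} For $t\in\bar I$ put $m(\ep)=\nu([t-\ep,t+\ep])/(1+H\ep)$. By (5.1), $m(\ep)\le C$ for $\Delta_0\le\ep\le\Delta_0^{1/4}$. For dyadic $\ep\in[\ep_*,\Delta_0]$, (4.3) gives $m(\ep)\le\ell_n^C(1+m(R))$. Since $\ep^{19/20}\le R\le\ep^{1/2}$, a bounded number of such steps leads into $[\Delta_0,\Delta_0^{1/4}]$. Hence $m(\ep)\le\ell_n^C$ for all dyadic $\ep\in[\ep_*,\Delta_0^{1/4}]$.

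It follows that $Q(t)\le\ell_n^C(1+H\ep)$ for dyadic $\ep\in[\ep_*,\ep_0]$ and $t\in\bar I$. The right side of (4.4) is then at most
\[
E(\ep)=\ell_n^C\big(1+\sqrt{H\ep}+\ep_0^{1/10}H\ep\big).
\]

\emph{Step 2: comparison of scales.} Let $\phi$ be even, with $\hat\phi\in C_0^\infty([-2,2])$ equal to $1$ on $[-1,1]$. Put $\phi_\ep(y)=\ep^{-1}\phi(y/\ep)$ and $\psi(y)=2\phi(2y)-\phi(y)$. Both $\psi$ and its primitive $\Psi(y)=\int_{-\infty}^y\psi$ have Fourier transforms supported in $1\le|u|\le4$, so (4.4) applies to both. If $t_1<t_2$ are the ends of $I$, then
\begin{align*}
\int_I\nu*(\phi_{\ep/2}-\phi_\ep)\,dt
&=\frac1\ep\int_I\sum_{\gamma\in W}\psi\Big(\frac{T_\gamma-t}\ep\Big)dt\\
&=\sum_{\gamma\in W}\Big[\Psi\Big(\frac{T_\gamma-t_1}\ep\Big)-\Psi\Big(\frac{T_\gamma-t_2}\ep\Big)\Big].
\end{align*}
The modulus of this quantity is at most
\[
\min(|I|/\ep,2)\,E(\ep)\le2\ell_n^C\big(1+\sqrt{H|I|}+\ep_0^{1/10}H|I|\big).
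\]
Summing over the $O(n)$ dyadic scales shows that $\int_I\nu*\phi_{\ep_*}$ and $\int_I\nu*\phi_{\ep_0}$ differ by an acceptable amount.

\emph{Step 3: the extreme scales.} We have
\[
|\mathbf 1_I-\mathbf 1_I*\phi_{\ep_*}|(t)\le C\Theta\Big(\frac{t-t_1}{\ep_*}\Big)+C\Theta\Big(\frac{t-t_2}{\ep_*}\Big).
\]
As $H\ep_*\le1$, Step 1 and (4.3) give $\nu(I)=\int_I\nu*\phi_{\ep_*}+O(\ell_n^C)$.

Finally, for $t\in I$ we compute $\nu*\phi_{\ep_0}(t)$ by dividing the window in (5.1) into intervals of length $\Delta_0$. The part of $\nu$ at distance more than $\frac12\Delta_0^{1/8}$ from $t_0$ contributes $O(1)$, by the rapid decay of $\phi$. Since $\int\phi_{\ep_0}=1$, $\|\phi_{\ep_0}\|_{L^1}\le C$ and $\|\phi_{\ep_0}'\|_{L^1}\le C/\ep_0$, we obtain
\[
\nu*\phi_{\ep_0}(t)=H\big(1+O(\kappa+\Delta_0/\ep_0)\big)+O(1).
\]
Integrating over $I$ completes the proof.
\end{proof}

\subsection{Spectral estimates}
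We call an admissible family \emph{coded} by $\Sigma_A^+$ if two conditions hold. First, $\OO_n$ contains all pairs $(m,\xi)$ with $m\le n$ and $\sigma^m\xi=\xi$. Second, for each $\omega$ there is a positive $f_\omega\in\FF_\theta$ with $T_{(m,\xi)}=f_\omega^m(\xi)$; here $\theta$ may depend on $\omega$.

\begin{prop}
For a coded admissible family, $f_\omega$ is almost surely weakly contracting.
\end{prop}

\begin{proof}
Let $\mathcal W_n$ consist of the sets $\{(n,\xi):\sigma^n\xi=\xi,\ \xi\in[w]\}$ with $|w|\le n$. Take $\psi$ with $\hat\psi=1$ on $1\le|u|\le2$. Fix $\omega$ for which Proposition 1 holds, and write $f=f_\omega$. Choose $m_1$ so that any two symbols can be joined by inserting a word of length $m_1$. Choose $K_0$ with $\theta^{K_0}\le e^{-2}$ and $Pd_0K_0\ge2$. For large $|u|$ put
\[
m=\lceil K_0\log|u|\rceil,\qquad n=3m+m_1,
\]
and let $\ep$ be dyadic with $1\le\ep|u|<2$. Then $\ep\in[e^{-Bn},e^{-n/B}]$ with $B$ independent of $u$.

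Fix $y\in\Sigma_A^+$ and a word $w$ of length $m$. Let $y'$ be the first $m$ symbols of $y$, and join $y'$ to $w$ by a word $w_1$ of length $m_1$. Let $W\in\mathcal W_n$ correspond to the cylinder $[y'w_1w]$. Its points $\xi_v=(y'w_1wv)^\infty$ are indexed by the words $v$ of length $m$ with $wvy$ admissible. By (2.1),
\[
f^n(\xi_v)=t_*+f^{2m}(wvy)+O(\theta^m), \tag{5.2}
\]
with $t_*$ independent of $v$. Put $Z_W=\sum_We^{-PT_\gamma}$. By (2.1), $e^{-Pf^n(\xi_v)}$ is comparable to $e^{-Pf^m(vy)}$ times a factor independent of $v$. By (2.2), $\sum_ve^{-Pf^m(vy)}\ge c$. Hence
\[
\max_{\gamma\in W}e^{-PT_\gamma}\le Ce^{-Pd_0m}Z_W\le C\ep^2Z_W. \tag{5.3}
\]

Let $I=[\min_WT_\gamma-1,\max_WT_\gamma+1]$. We have $\hat\psi(\ep u)=1$ and $e^{P|I|}\le\ep^{-C}$, and $\psi$ decays rapidly. So the substitution $t=T_\gamma-\ep s$ gives
\[
\frac1\ep\int_Ie^{(-P+iu)t}\,\psi\Big(\frac{T_\gamma-t}\ep\Big)dt=e^{(-P+iu)T_\gamma}\big(1+O(\ep)\big).
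\]
Sum over $W$ and apply (4.4), whose right side is at most $2\ell_n^C(\ep^{-1/10}+\ep^{1/10}Q(t))$. The definition of $Q$ gives $\ep^{-1}\int e^{-Pt}Q(t)\,dt\le CZ_W$, and (5.3) gives $\int_Ie^{-Pt}dt\le C\ep^2Z_W$. Therefore
\[
\Big|\sum_{\gamma\in W}e^{(-P+iu)T_\gamma}\Big|\le C\ell_n^C\ep^{1/10}Z_W\le|u|^{-1/20}Z_W.
\]
Since $|u|\theta^m\le|u|^{-1}$, (5.2) turns this into
\[
\Big|\sum_ve^{(-P+iu)f^{2m}(wvy)}\Big|\le C|u|^{-1/20}\sum_ve^{-Pf^{2m}(wvy)}.
\]

For $F\in\FF_\theta$ we have $F(wvy)=F(x_w)+O(|u|^{-1}\|F\|_{\theta,u})$. Summing over $w$ and using (2.2), we get $\|\LL_u^{2m}F\|_\infty\le C|u|^{-1/20}\|F\|_{\theta,u}$. By (2.3), all powers of $\LL_u$ have norm at most $C$, and
\[
\|\LL_u^{3m}\|_{\theta,u}\le C|u|^{-1/20}\le|u|^{-1/30}.
\]
Thus for every $j\ge0$,
\[
\|\LL_u^j\|_{\theta,u}\le C|u|^{-\lfloor j/3m\rfloor/30}\le C|u|^{1/30}e^{-cj},
\]
with $c$ independent of $u$. A weighted geometric mean of this bound and the bound $C$ gives (1.2) for every $\beta>0$.
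\end{proof}

\subsection{Proofs of Theorems 1 and 3(a)}
The next proposition collects what is needed in all four settings.

\begin{prop}
For a coded admissible family the following hold almost surely, with $\ell_n^C$ and $\ell_{\lceil T\rceil}^C$ in place of $n^C$ and $T^C$.

{\rm(i)} The function $f_\omega$ satisfies the conclusions of Theorems $1$ and $3${\rm(a)}.

{\rm(ii)} Let $\mathcal P\subset\bigcup_n\OO_n$ be a non-random set such that $\gamma\in\mathcal P$ and $T_\gamma\le c_0n$ imply $\gamma\in\OO_n$, for some $c_0>0$. If the counting function of the periods of $\mathcal P$ satisfies $(1.1)$, then it satisfies $(1.6)$.
\end{prop}

\begin{proof}
(ii) Take $n=\lceil(T+2)/c_0\rceil$, $W=\mathcal P\cap\OO_n$ and $b$ small. For $\Delta\ge e^{-bn}$, (1.6) follows from (1.1). Moreover (1.1) gives (5.1) with $t_0=T$, $H=e^{hT}/T$ and $\kappa=O(e^{-cT})$. Proposition 2 then covers $\Delta\le e^{-bn}$.

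(i) By Proposition 3, $f_\omega$ is weakly contracting, and hence non-lattice. Take $\rho$ from (1.2) with $\beta=1$, and $0<b<\min(|\log\rho|/3,h(m_0)/2)$. Let $W$ consist of all pairs $(n,\xi)$, or of those for which $n$ is the least period of $\xi$. Theorem 2(a) and the note after its proof give (1.4) when $|I|\ge e^{-bn}$. They also give (5.1) for $|t_0-n\alpha|\le\sqrt n$, with $H=e^{Pt_0}G_n(t_0)$ and $\kappa=O(n^{-1/2})$. For shorter intervals (1.4) follows from Proposition 2, since
\[
\ell_n^C\sqrt{H|I|}\le n^{-1/2}H|I|+n^{1/2}\ell_n^{2C}.
\]
For the interval in (1.3), $\lambda_n(I)$ is asymptotic to the right side of (1.3). This is of order $\ep_ne^{nh(m_0)}/\sqrt n$, which proves the last assertion of Theorem 1.

For the suspension flow, apply (ii) and Lemma 2 to a set $\mathcal P$ containing one pair for each primitive periodic orbit. For $\sum_mN_m$, repeat the proof of (ii) with $W$ the set of all pairs in $\OO_n$ and $H=e^{PT}/\alpha$.
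\end{proof}

It remains to construct the family. Let $J_L$ be the set of words of length $L$, and put
\[
\eta_L=\theta^{2L},\qquad V_L=\eta_L\sum_{w\in J_L}\omega_w\chi_w.
\]
Then $\|V_L\|_\infty+|V_L|_\theta\le C\theta^L$, so $V_\omega$ converges in $\FF_\theta$. Let $f_\omega=f+V_\omega$, and let $\OO_n$ be the set of pairs $(m,\xi)$ with $m\le n$ and $\sigma^m\xi=\xi$. For $\gamma=(m,\xi)$ take
\[
a_{\gamma w}=\eta_L\,\#\{0\le i<m:\sigma^i\xi\in[w]\}.
\]
Then (A1) holds with no error, and (A2) holds since $\sum_wa_{\gamma w}\le n\eta_L$.

If $\gamma$ is not $\eta_L$-free of $\Gamma$, every word of length $L$ in $\xi$ occurs in some member of $\Gamma$. There are at most $n^3$ such words, and $\xi$ is determined by $m$ and $\lceil n/L\rceil$ of them. So at most $n^{1+3\lceil n/L\rceil}$ elements are not free, which is (A3). Theorems 1 and 3(a) now follow from Proposition 4. \qed

\subsection{Clusters of periods}
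We justify Remark 1. Take the full shift on $\{0,1\}$, a prime $k$, $\theta<2^{-4k}$, and any $f\in\FF_\theta$ with $1<f<2$. Consider the periodic points given by the words
\[
0^{i_1}1\,0^{i_2}1\cdots0^{i_k}1,\qquad i_j\ge m,\quad i_1+\dots+i_k=2km,
\]
of length $n=k(2m+1)$. They define at least $cm^{k-1}$ primitive orbits. For $0\le l\le i_j$, the point that has $l$ zeros before the $j$-th symbol $1$ is within $\theta^{l+m}$ of $0^l10^\infty$. Hence all the periods equal
\[
nf(0^\infty)+k\sum_{l\ge0}\big(f(0^l10^\infty)-f(0^\infty)\big)+O(\theta^m).
\]
They therefore lie in an interval $(T,T+\Delta]$ with $\Delta=O(\theta^m)$ and $T\le2n$. Since $P\le\log2$, this interval has $\lambda=O((2^{4k}\theta)^m)=o(1)$. Thus (1.6) forces $C\ge k-1$.

\section{General hyperbolic flows over basic sets}

\subsection{Smooth perturbations}
The following construction is used in Sects.~6--8. Let $\mathcal M$ be a closed smooth Riemannian manifold and $s_L=e^{-L}$. Let $\{z_j\}_{j\in J_L}$ be a maximal $s_L$-separated set. Choose smooth functions $0\le\chi_j\le1$ that equal $1$ on $B(z_j,2s_L)$, vanish outside $B(z_j,3s_L)$, and satisfy $\|\chi_j\|_{C^m}\le C_ms_L^{-m}$. Their supports have bounded overlap. Put
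\[
V_L=A_L\sum_{j\in J_L}\omega_j\chi_j,\qquad
A_L=\begin{cases}s_L^{r+4},&r<\infty,\\ s_L^{4+\log L},&r=\infty.\end{cases}
\]
Then $\|V_L\|_{C^m}\le C_mA_Ls_L^{-m}$, so $V_\omega$ converges in $C^r(\mathcal M)$. Since $A_L\le s_L^4$, we also have
\[
\|V_L\|_{C^1}^2\le C(A_Ls_L^{1/2})^{4/3}. \tag{6.1}
\]
We shall take $\eta_L=cA_Ls_L^{1/2}$ or $\eta_L=cA_L$. Both sequences are of the first type in Sect.~4.2 if $r<\infty$, and of the second type if $r=\infty$.

\subsection{Proof of Theorem 3(b)}
Let $\varphi_t$ be the flow and $\Lambda$ the basic set. The time change by $\tau$ divides the vector field by $\tau$, so a closed orbit $\gamma$ acquires the period $\int_\gamma\tau$.

We use the following consequences of Bowen's coding (\cite{B2}, \cite[Ch.~9]{PP}). The flow on $\Lambda$ is a boundedly finite-to-one factor of a suspension over a subshift, which we may take to be aperiodic. For every positive H\"older function $\tau$ on $\Lambda$ there are $\theta$ and a positive $f_\tau\in\FF_\theta$ such that $f_\tau^m(\xi)$ is the integral of $\tau$ along the closed orbit, possibly repeated, that is coded by $(m,\xi)$. The number $P$ of $f_\tau$ is the entropy $h$ of the time-changed flow. The counting functions of this flow and of the suspension under $f_\tau$ differ by $O(e^{(h-c)T})$.

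Let $\OO_n$ consist of the pairs $(m,\xi)$ with $m\le n$, together with the set of primitive closed orbits of $\varphi_t$ in $\Lambda$ of period at most $n$. Each element describes a closed orbit traversed for a time at most $Cn$. Each primitive orbit underlies at most $Cn^2$ elements. With $\mathcal M=M$, put
\[
T_\gamma=\int_\gamma(\tau+V_\omega),\qquad a_{\gamma j}=A_L\int_\gamma\chi_j,\qquad \eta_L=cA_Ls_L^{1/2}.
\]
Condition (A1) holds with no error. The vector field does not vanish on $\Lambda$, so $a_{\gamma j}\le CnA_Ls_L$. Also $\sum_ja_{\gamma j}\le CnA_L$, and (A2) follows.

To check (A3), fix a small $t_1>0$, less than every period. Call a time $t$ \emph{far} if $\gamma(t)$ is at distance more than $4s_L$ from all the orbits in $\Gamma$. If $t$ is far and $z_j$ is within $s_L$ of $\gamma(t)$, then $j\notin J(\Gamma)$ and $a_{\gamma j}\ge cA_Ls_L$. The sum of $a_{\gamma j}$ over all these $j$ is at least $A_L$ times the measure of the far times. So, if the constant in $\eta_L$ is small, $\gamma$ is $\eta_L$-free of $\Gamma$ whenever the far times have measure at least $t_1/2$. If $\gamma$ is not free, we conclude that
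\[
\text{in every time interval of length $t_1$, at least half the times are not far.} \tag{6.2}
\]

By expansivity there is $\delta_0>0$ such that two closed orbits coincide if their periods differ by at most $\delta_0$ and they stay $\delta_0$-close for a whole period \cite{B1}. Mark at most $Cn^3$ points on the orbits of $\Gamma$, at sufficiently small fixed time steps. Trajectories diverge at most exponentially. So (6.2) implies, for large $L$, that for every $t$ there is a marked point $x$ with
\[
{\rm dist}\big(\gamma(t+s),\varphi_s(x)\big)\le\delta_0/2,\qquad 0\le s\le cL. \tag{6.3}
\]
Record such a point for $t=0,cL,2cL,\dots$ until a period is covered, and record the primitive period up to $\delta_0$. These data determine the primitive orbit, and they take at most $n^{C(1+n/L)}$ values. This proves (A3).

The family is therefore admissible and coded. By Proposition 3 and Lemma 2, the suspension almost surely satisfies (1.1), and hence so does the time-changed flow. Proposition 4(ii), applied to the primitive closed orbits, gives (1.6). \qed

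\section{Geodesic flows on manifolds of negative curvature}

We prove Theorem 3(c). Here $\mathcal X$ is the space of symmetric $2$-tensors of class $C^r$ on $M$. Fix a smooth metric $g_*$, apply Sect.~6.1 to $(M,g_*)$, and put $g_\omega=g+V_\omega g_*$. By Sect.~2.2 we may assume that the $g_\omega$ form a small compact convex set of negatively curved metrics.

Fix one of these metrics and define $\OO_n$ for its geodesic flow as in Sect.~6.2. Each element of $\OO_n$ determines a free homotopy class. Let $T_\gamma$ be the length of the unique closed $g_\omega$-geodesic in this class. By structural stability \cite{LMM}, the geodesic flow of $g_\omega$ is conjugate to a H\"older time change of the fixed flow, and the conjugacy respects free homotopy classes. So the facts on coding in Sect.~6.2 apply, and it remains to verify (A1)--(A3).

Let $g'=g_\omega-V_Lg_*$. Represent $\gamma$ by its $g'$-geodesic, parametrized by arc length. Let $b_\gamma$ be its length, and put
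\[
a_{\gamma j}=\tfrac12A_L\int_\gamma\chi_j\,g_*(\dot\gamma,\dot\gamma)\,dt,\qquad \eta_L=cA_Ls_L^{1/2}.
\]
Write $q=V_Lg_*$, and let $l(s)$ be the length of the geodesic in the class of $\gamma$ for the metric $g'+sq$, $0\le s\le1$. The first variation formula gives $l'(0)=\sum_ja_{\gamma j}\omega_j$.

For the second derivative we use a standard computation, which also appears in \cite{DK}. Let $\mathcal I$ be the index form on periodic normal fields. Negative curvature gives $\mathcal I(X,X)\ge c\|X\|_{H^1}^2$. In particular the geodesic is non-degenerate and depends differentiably on $s$. Let $X$ be its normal variation field. Differentiating the condition that the geodesic is critical for the length gives
\[
\mathcal I(X,X)\le C\|q\|_{C^1}\,l^{1/2}\|X\|_{H^1},\qquad\text{hence}\qquad \mathcal I(X,X)\le Cl\|q\|_{C^1}^2.
\]
Since $l''=-\frac14\int q(\dot\gamma,\dot\gamma)^2dt-\mathcal I(X,X)$, we get $|l''|\le Cn\|V_L\|_{C^1}^2$. Now (A1) follows from (6.1).

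The proofs of (A2) and (6.2) are unchanged, with distances measured in $M$ and with $t_1$ much smaller than the injectivity radius. We must only pass from closeness in $M$ to closeness in phase space. Cut the geodesics of $\Gamma$ into at most $Cn^3$ arcs of length at most $t_1$. Suppose that $\gamma$ is not free. By (6.2), in each time interval of length $t_1$ it spends a time at least $cn^{-3}$ within $4s_L$ of a single arc. So two points of $\gamma$, a time at least $cn^{-3}$ apart, are $Cs_L$-close to that arc.

The initial direction of a short geodesic is a Lipschitz function of its ends, with constant inversely proportional to its length. Hence the velocity of $\gamma$ at the first point is within $Cn^3s_L\le Cs_L^{1/2}$ of a unit vector tangent to the arc; here we used $n\le L^2$. This gives (6.3), with the marked points taken among the unit vectors tangent to $\Gamma$ in both orientations.

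Two closed geodesics that stay $\delta_0$-close for a period, and whose lengths differ by at most $\delta_0$, are freely homotopic and so coincide. The count in Sect.~6.2 therefore proves (A3), and the proof ends as it did there. \qed

\section{Open billiard flows}

We prove Theorem 4. Let $\mathcal M$ be the disjoint union of $\kappa_0$ copies of $S^{d-1}$, and describe $K$ by
\[
S(i,\nn)=\max_{p\in K_i}\langle p,\nn\rangle,\qquad (i,\nn)\in\mathcal M.
\]
The boundaries are $C^r$ with positive curvature exactly when $S\in C^r$ and $\nabla^2S+S\,{\rm Id}>0$. The point of $\partial K_i$ with outer normal $\nn$ is then $S\nn+\nabla S$ \cite[Sect.~2.5]{Sc}. We take the obstacle with support function $S-V_\omega$; note that $-V_\omega$ has the same law as $V_\omega$.

Let $A(i,j)=1$ for $i\ne j$ and $A(i,i)=0$. Closed billiard trajectories correspond bijectively, through their itineraries, to periodic orbits of the shift. Their lengths are the periods of a positive function in some $\FF_\theta$ (\cite{I}, \cite[Sect.~8]{PS}). Let $\OO_n$ be the set of pairs $(m,\xi)$ with $m\le n$.

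Fix $L$ and write $S'=S-V_\omega+V_L$. For the obstacle $S'$, let $p_i$ ($i\bmod m$) be the reflection points of $\gamma=(m,\xi)$. Let $\nn_i$ be the outer normals, $v_i$ the outgoing unit velocities and $b_\gamma$ the length. The law of reflection says that $v_i-v_{i-1}=\mu_i\nn_i$ with $0<\mu_i\le2$. The no-eclipse condition keeps $p_i$ away from the segment $[p_{i-1},p_{i+1}]$, so $\mu_i\ge c$.

For arbitrary points $q_i$, summation by parts gives
\[
\sum_i|q_{i+1}-q_i|\ge\sum_i\langle v_i,q_{i+1}-q_i\rangle=-\sum_i\mu_i\langle\nn_i,q_i\rangle, \tag{8.1}
\]
with equality for $q_i=p_i$. Thus $b_\gamma=-\sum_i\mu_iS'(\xi_i,\nn_i)$. It also follows from (8.1), for any of our obstacles, that a closed trajectory is the shortest polygon with vertices in the successive bodies of its itinerary.

Apply (8.1) to the reflection points $q_i$ for the obstacle $S'-V_L$. Since $\langle\nn_i,q_i\rangle\le(S'-V_L)(\xi_i,\nn_i)$, we obtain
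\[
T_\gamma\ge b_\gamma+\sum_i\mu_iV_L(\xi_i,\nn_i).
\]
For the opposite inequality take $q_i=p_i-(V_L\nn_i+\nabla V_L)(\xi_i,\nn_i)$, the point of the perturbed boundary with normal $\nn_i$. Minimality and Taylor's formula give
\[
T_\gamma\le\sum_i|q_{i+1}-q_i|\le b_\gamma+\sum_i\mu_iV_L(\xi_i,\nn_i)+Cn\|V_L\|_{C^1}^2.
\]
By (6.1), condition (A1) holds with
\[
a_{\gamma j}=A_L\sum_i\mu_i\chi_j(\xi_i,\nn_i),\qquad \eta_L=cA_L.
\]
Condition (A2) holds since $\sum_ja_{\gamma j}\le CnA_L$.

The trajectories in $\Gamma$ give at most $n^3$ points $(\xi_i,\nn_i)$ of $\mathcal M$, which we call marked. If some point of $\gamma$ is farther than $4s_L$ from all marked points, there is $j\notin J(\Gamma)$ with $a_{\gamma j}\ge cA_L$, and $\gamma$ is free. So if $\gamma$ is not free, each pair of its consecutive points lies within $4s_L$ of a pair of marked points. This pair determines $(p_i,v_i)$ up to $Cs_L$.

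Suppose that two trapped trajectories leave the same body with sufficiently close positions and velocities. By the no-eclipse condition they next hit the same body. As $\mu_i\ge c$, their distance in phase space grows at that reflection by at most a constant factor. Hence the marked pair determines the next $cL$ symbols of $\xi$. So $\gamma$ is determined by $m$ and at most $1+n/(cL)$ marked pairs, which proves (A3).

The family is admissible and coded, and Proposition 4(i) applies. Each primitive trajectory with $n$ reflections corresponds to $n$ points of least period $n$. This gives all the assertions of Theorem 4. \qed

\end{document}
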